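\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{enumitem}
\usepackage{stmaryrd}
\usepackage[text={480pt,630pt},centering]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\dd}{\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\NB}{\mathbb{N}^{\mathrm{B}}}
\newcommand{\None}{\mathbb{N}^{(1)}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\hgt}{\mathfrak{h}}
\newcommand{\seg}[2]{\llbracket #1,#2\rrbracket}
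\newcommand{\ind}[1]{\mathbf{1}_{\{#1\}}}
\newcommand{\diam}{\operatorname{diam}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\title{Quasiconformal rigidity of stable trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Brownian tree, stable trees, quasisymmetric maps, rigidity, Bismut decomposition}
\subjclass[2020]{60J80, 30L10, 60G55}

\begin{document}

\begin{abstract}
Bonk and Meyer asked whether two independent samples of the Brownian continuum random tree are almost surely quasisymmetrically equivalent. We prove that almost surely they are not. More generally, if $\cT$ and $\cT'$ are independent stable trees with arbitrary indices in $(1,2]$, then no nonempty open subset of $\cT$ embeds into $\cT'$ with finite dilatation at every point, and the only such embedding into $\cT$ itself is the inclusion. Every other embedding has dilatation at least of order $\log\log\log(1/r)$ on the scales larger than $r$. By contrast, every Borel quasisymmetric invariant of the Brownian tree is almost surely constant. The rigidity comes from zooming in at a branching point, where one sees a scale-invariant Poisson process of subtrees, and from the entropy of the order in which these subtrees are grafted.
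\end{abstract}

\maketitle

\section{Introduction}

The stable tree with index $\gamma\in(1,2]$ is a random compact real tree \cite{LGLJ,DLG02,DLG05}. It describes the shape of large critical Bienaymé-Galton-Watson trees whose offspring law is attracted to a $\gamma$-stable law \cite{Duq}, and for $\gamma=2$ it is Aldous' Brownian continuum random tree \cite{Ald91}. Its topology is not random. The Brownian tree is almost surely homeomorphic to a deterministic self-similar tree, see Croydon and Hambly \cite{CH} and Bonk and Tran \cite{BT}, and two independent stable trees with the same index are almost surely homeomorphic \cite{BT}.

It is natural to ask whether the geometry is also deterministic when only relative distances are retained, up to a bounded distortion. A homeomorphism $f\colon(X,d)\to(X',d')$ is \emph{quasisymmetric} if there is a homeomorphism $\eta$ of $[0,\infty)$ such that, for $x,y,z\in X$ and $t>0$,
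\[
d(x,y)\leqslant t\,d(x,z)\quad\Longrightarrow\quad d'(f(x),f(y))\leqslant\eta(t)\,d'(f(x),f(z)).
\]
The existence of such a map is an equivalence relation between metric spaces, see \cite{Hei}. Bonk and Meyer \cite{BM} characterized the equivalence class of the self-similar tree of \cite{BT}. They observed that the Brownian tree is not in this class, and asked whether it nevertheless has a deterministic class of its own \cite[Problem 9.1]{BM}: \emph{are two independent samples of the Brownian tree almost surely quasisymmetrically equivalent?}

To our knowledge this question has remained open. The closest results are the following. Troscheit \cite{Tro} proved that the Brownian tree has no quasisymmetric embedding into a doubling space. Miller and Tian \cite{MTtree} proved that its conformal dimension is $1$. Neither fact distinguishes between two samples. Budzinski and Sénizergues \cite{BS} showed that there is no $(1-\epsilon)$-Hölder homeomorphism between two independent Brownian trees when $\epsilon$ is small. A quasisymmetric map between trees is Hölder, but with an arbitrarily small exponent, and homeomorphisms with a small Hölder exponent do exist \cite[Appendix A]{BS}. Finally, Miller and Tian \cite{MTsphere} recently proved that two independent Brownian \emph{spheres} are not quasisymmetrically equivalent and that the Brownian sphere has no nontrivial quasisymmetric automorphism. Their proof uses the conformal structure of the sphere and the almost everywhere differentiability of planar quasiconformal maps, which are not available for trees.

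We answer the question of Bonk and Meyer in the negative, for all stable trees and for a much larger class of maps. By an \emph{embedding} we mean a continuous injective map $f\colon(X,d)\to(X',d')$. Its dilatation at $x\in X$ on scale $r>0$, and its dilatation at $x$, are
\begin{equation}\label{eq: dilatation}
\begin{aligned}
K_f(x,r)&=\sup\left\{\frac{d'(f(x),f(y))}{d'(f(x),f(z))}\colon\, y,z\in X,\ d(x,y)\leqslant d(x,z)=r\right\},\\
K_f(x)&=\limsup_{r\to0}K_f(x,r),
\end{aligned}
\end{equation}
where the supremum of the empty set is $0$. A quasisymmetric map satisfies $K_f(x,r)\leqslant\eta(1)$ for all $x$ and $r$. Weakly quasisymmetric maps, and maps which are quasiconformal in the metric sense, satisfy $\sup_xK_f(x)<\infty$. Our first result excludes even the pointwise finiteness of $K_f$.

\begin{thm}\label{thm: independent}
Take two independent normalized stable trees $\cT$ and $\cT'$, with indices $\gamma,\gamma'\in(1,2]$. Almost surely, for every nonempty open set $O\subset\cT$ and every embedding $f\colon O\to\cT'$, the set $\{x\in O\colon\,K_f(x)=\infty\}$ is dense in $O$. In particular, almost surely $\cT$ and $\cT'$ are not quasisymmetrically equivalent.
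\end{thm}

It follows that each quasisymmetric equivalence class has probability zero, see Corollary \ref{cor: no model}. Different parts of a single tree cannot be matched either.

\begin{thm}\label{thm: rigid}
A normalized stable tree $\cT$ with index $\gamma\in(1,2]$ almost surely has the following property. If $O\subset\cT$ is open and $f\colon O\to\cT$ is an embedding with $K_f(x)<\infty$ for all $x\in O$, then $f(x)=x$ for all $x\in O$. In particular, the identity is the only quasisymmetric embedding of $\cT$ into itself, and no two distinct open subsets of $\cT$ are quasisymmetrically equivalent.
\end{thm}

Both theorems come from a lower bound on the speed at which the dilatation blows up. For small $r>0$ we write
\[
\Lambda(r)=\log\log\log(1/r).
\]
The bound is stated here for maps defined on the whole tree. Its local form, which also covers self-embeddings, is Theorem \ref{thm: general}.

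\begin{thm}\label{thm: rate}
In the setting of Theorem \ref{thm: independent}, almost surely every embedding $f\colon\cT\to\cT'$ satisfies
\[
\liminf_{r\to0}\frac{1}{\Lambda(r)}\,\sup_{x\in\cT}\,\sup_{\rho\geqslant r}K_f(x,\rho)\geqslant\frac{\gamma(\gamma'-1)}{100\,\gamma'(\gamma-1)}.
\]
\end{thm}

We do not know whether the triple logarithm is the optimal rate.

Our starting point is the work of Nassif \cite{Nas} on the shape of the stable tree near its root. By combining the scaling property with Bismut's decomposition, it shows that the conditioning on the total mass disappears when one zooms in. What remains is a branch carrying a scale-invariant Poisson process of subtrees, independent of the macroscopic tree. We use this mechanism at the branching points. They are countably many and an embedding preserves them, so it is enough to compare two fixed ones. As we need infinitely many scales at once, we replace the convergence in distribution of \cite{Nas} by an absolute continuity statement. We keep only the position $s$ and the height $u$ of each subtree. This gives a \emph{comb}, whose teeth form a Poisson process with intensity $\frac{\gamma}{\gamma-1}\,\dd s\,u^{-2}\dd u$.

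The idea of looking for exceptional scales around a branching point appears in a footnote of \cite{BS}, where it is used to rule out Lipschitz homeomorphisms. A quasisymmetric map, however, may send the $k$-th dyadic scale to any dyadic scale of index comparable to $k$, and it may deform an exceptional configuration into a much more likely one. Freedom of this kind can be enough to match two independent random objects: Basu and Sly \cite{BaSl} proved that two independent Poisson processes on the line are roughly isometric. We therefore use a large family of configurations. The first comb may show any member of the family, while the second has to reproduce the member that was shown.

A configuration consists of $n=2^m$ consecutive cells, each containing one tooth from each of $m$ dyadic classes of heights. Within each cell the classes come in a random order, so there are $(m!)^n$ configurations. A map with dilatation $K$ can distort the lengths of the cells considerably. But it must keep each tooth comparable to the stretch of branch around it, and by the inequality of arithmetic and geometric means nothing is gained by making the cells unequal. As a result, allowing dilatation $K$ multiplies the frequency of a given configuration by at most $(CK)^{mn}$. This is far less than $(m!)^n$ as soon as $m$ is a large multiple of $K$. The factorial plays the same role here as in the classical first moment bound for increasing subsequences.

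\begin{remark}
Independence matters in Theorem \ref{thm: independent} even when the indices differ. Curien and Haas \cite{CuHa} showed that for $\gamma'<\gamma$ the stable tree with index $\gamma'$ contains a randomly rescaled copy of a stable tree with index $\gamma$. That copy is of course not independent of the tree containing it.
\end{remark}

Our last result shows that the question of Bonk and Meyer could not have been settled by computing an invariant. Denote by $\mathbb{K}$ the space of isometry classes of compact metric spaces, with the Gromov-Hausdorff topology.

\begin{thm}\label{thm: zero-one}
Let $\cT$ be the Brownian tree. If a Borel set $A\subset\mathbb{K}$ is stable under bi-Lipschitz homeomorphisms, then $\P(\cT\in A)\in\{0,1\}$. Consequently, every Borel map from $\mathbb{K}$ to a standard Borel space which is constant on quasisymmetric equivalence classes takes an almost surely constant value at $\cT$.
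\end{thm}

Thus the class of the Brownian tree is random, but no Borel invariant detects this. In particular there is no complete Borel invariant for quasisymmetric equivalence, even on a set of trees of full measure.

Section \ref{section: real trees} contains the deterministic reduction from trees to combs. Section \ref{section: stable tree} describes the combs of the stable tree. The main estimate, on two independent Poisson combs, is in Section \ref{section: zooming}. Theorems \ref{thm: independent}, \ref{thm: rigid} and \ref{thm: rate} are deduced in Section \ref{section: embeddings}, and Theorem \ref{thm: zero-one} is proved in Section \ref{section: zero-one}. Two computations are deferred to Section \ref{section: technical}.

\section{Real trees and combs}\label{section: real trees}

\subsection{Real trees}
A real tree is a metric space $(T,d)$ in which any two distinct points $x,y$ are the ends of a unique arc $\seg{x}{y}$, this arc being isometric to an interval. We call these arcs \emph{segments}, so a segment is never a single point. We write $\xi_{x,y}\colon[0,d(x,y)]\to\seg{x}{y}$ for the isometry with $\xi_{x,y}(0)=x$. All our trees are compact and have more than one point. Every nonempty open subset of such a tree contains a segment.

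We use the following standard facts, see \cite{Eva}. The connected components of $T\setminus\{x\}$ are open. Two points $y,z\neq x$ lie in the same component if and only if $\seg{x}{y}$ and $\seg{x}{z}$ share an initial segment. Otherwise these two segments meet only at $x$, and their union is $\seg{y}{z}$. The point $x$ is a \emph{branching point} if $T\setminus\{x\}$ has at least three components.

Let $0<s<d(x,y)$ and $p=\xi_{x,y}(s)$. The subtree grafted on $\seg{x}{y}$ at $p$ is the union of $\{p\}$ and of the components of $T\setminus\{p\}$ which contain neither $x$ nor $y$. It is compact. We denote its height by
\begin{equation}\label{eq: comb of a segment}
h_{x,y}(s)=\max\{d(p,z)\colon\, z\text{ belongs to the subtree grafted on }\seg{x}{y}\text{ at }p\},
\end{equation}
and we set $h_{x,y}(s)=0$ for $s\geqslant d(x,y)$. For $s<d(x,y)$, the number $h_{x,y}(s)$ is positive if and only if $p$ is a branching point. It depends only on $p$ and on the two components of $T\setminus\{p\}$ which the segment meets.

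\subsection{Combs}
A \emph{comb} is a function $h\colon(0,\infty)\to[0,\infty)$ such that $\{s\leqslant t\colon\,h(s)>\delta\}$ is finite for all $t,\delta>0$. A \emph{tooth} of $h$ is a point $s$ with $h(s)>0$. We identify $h$ with the point measure $\sum\delta_{(s,h(s))}$, the sum being over the teeth. By compactness, the functions $h_{x,y}$ are combs. The \emph{dilation} of $h$ by $c>0$ is the comb $s\mapsto c\,h(s/c)$.

A \emph{time change} is a continuous and strictly increasing function $\phi\colon[0,a]\to[0,\infty)$, for some $a>0$, with $\phi(0)=0$. Given two combs $h,h'$ and numbers $K,r>0$, we say that $\phi$ is \emph{$(K,r)$-admissible} from $h$ to $h'$ if the following conditions hold.
\begin{enumerate}[label=(\Alph*),leftmargin=*]
\item For every $s\in[r,a/2]$, we have $\phi(2s)-\phi(s)\leqslant K\phi(s)$.
\item For every $s\in(0,a]$ with $r\leqslant h(s)\leqslant a$ and every $t\in[0,a]$ with $|t-s|\leqslant h(s)$, we have
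\[
|\phi(t)-\phi(s)|\leqslant K\,h'(\phi(s)).
\]
\end{enumerate}
Let $D_\phi(r)\in[0,\infty]$ be the infimum of the $K$ for which $\phi$ is $(K,r)$-admissible. It is nonincreasing in $r$, and it does not increase when $\phi$ is restricted to a smaller interval $[0,a']$. For $\kappa>0$, we say that $h$ is \emph{$\kappa$-incompatible} with $h'$ if
\begin{equation}\label{eq: incompatible}
\liminf_{r\to0}\frac{D_\phi(r)}{\Lambda(r)}\geqslant\kappa\qquad\text{for every time change }\phi.
\end{equation}
Two combs have the same \emph{germ} if they agree on $(0,\delta)$ for some $\delta>0$.

\begin{lemma}\label{lemma: germ}
Whether $h$ is $\kappa$-incompatible with $h'$ depends only on the germs of $h$ and $h'$. It is not affected by dilating $h$ by $c>0$ and $h'$ by $c'>0$.
\end{lemma}
\begin{proof}
Fix $\delta>0$. By restriction, it is enough to check \eqref{eq: incompatible} when $a<\delta$ and $\phi(a)<\delta$. In that case (A) and (B) only involve the values of the combs on $(0,\delta)$. Next, $\phi$ is $(K,r)$-admissible from $h$ to $h'$ if and only if the time change $s\mapsto c'\phi(s/c)$, defined on $[0,ca]$, is $(K,cr)$-admissible for the dilated combs. Since $\Lambda(cr)\sim\Lambda(r)$ as $r\to0$, the second claim follows.
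\end{proof}

The set of pairs $(h,h')$ for which \eqref{eq: incompatible} fails is the projection of a Borel set along the variable $(a,\phi)$. It is therefore analytic, hence universally measurable. We work with completed measures throughout.

The next lemma is the only place where the geometry of an embedding is used.

\begin{lemma}\label{lemma: transfer}
Let $(T,d)$ and $(T',d')$ be compact real trees, $O\subset T$ an open set and $f\colon O\to T'$ an embedding.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item If $b\in O$ is a branching point of $T$, then $f(b)$ is a branching point of $T'$.
\item Let $\seg{x}{y}\subset O$. Let $a\in(0,d(x,y))$ be so small that the closed $a$-neighborhood of $\seg{x}{y}$ is contained in $O$. Then $\phi(s)=d'(f(x),f(\xi_{x,y}(s)))$, $s\in[0,a]$, is a time change. For the combs $h=h_{x,y}$ and $h'=h_{f(x),f(y)}$, it satisfies
\begin{equation}\label{eq: transfer}
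D_\phi(r)\leqslant\sup_{p\in\seg{x}{y}}\ \sup_{r\leqslant\rho\leqslant a}K_f(p,\rho),\qquad 0<r\leqslant a.
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
A segment $\seg{p}{q}\subset O$ is mapped homeomorphically onto an arc with ends $f(p)$ and $f(q)$, that is, onto $\seg{f(p)}{f(q)}$. A branching point $b\in O$ is an end of three segments in $O$ which pairwise meet only at $b$. Their images pairwise meet only at $f(b)$, which gives (i).

For (ii), write $\xi=\xi_{x,y}$. By the first sentence of the proof, $\phi$ is a time change and
\[
d'(f(\xi(s)),f(\xi(t)))=|\phi(t)-\phi(s)|,\qquad s,t\in[0,a].
\]
Let $K$ be any number larger than the right-hand side of \eqref{eq: transfer}. If $s\in[r,a/2]$, the points $\xi(2s)$ and $\xi(0)$ are both at distance $s$ from $\xi(s)$. So $K_f(\xi(s),s)\leqslant K$ gives (A).

Now take $s,t$ as in (B). Let $p=\xi(s)$ and let $z$ realize the maximum in \eqref{eq: comb of a segment}. Since $d(p,z)=h(s)\leqslant a$, the segment $\seg{p}{z}$ lies in $O$. It meets $\seg{x}{y}$ only at $p$, so $\seg{f(p)}{f(z)}$ meets $\seg{f(x)}{f(y)}$ only at $f(p)$. Hence $f(z)$ belongs to the subtree grafted on $\seg{f(x)}{f(y)}$ at $f(p)$. As $d(p,\xi(t))\leqslant d(p,z)=h(s)\in[r,a]$, we obtain
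\[
|\phi(t)-\phi(s)|\leqslant K\,d'(f(p),f(z))\leqslant K\,h'(\phi(s)).\qedhere
\]
\end{proof}

\section{The stable tree and its combs}\label{section: stable tree}

Fix $\gamma\in(1,2]$. Let $\N$ be the excursion measure of the Lévy tree with branching mechanism $\psi(q)=q^\gamma$. Under $\N$, the tree $\cT$ has a root $\emptyset$, a mass measure $\mu$ of total mass $\sigma$, and a height $\hgt=\max_xH(x)$, where $H(x)=d(\emptyset,x)$. We need the following known properties.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item \textbf{Mass and height} \cite{DLG02,DLG05}. The measure $\mu$ has no atom and has full support, $\N$-a.e. Moreover
\[
v(u):=\N[\hgt>u]=((\gamma-1)u)^{-1/(\gamma-1)},\qquad u>0.
\]
\item \textbf{Normalization} \cite[Lemma 3.1]{Nas}. Let $\mathsf{norm}(\cT)$ be obtained from $\cT$ by dividing masses by $\sigma$ and distances by $\sigma^{1-1/\gamma}$. The law $\None$ of the normalized stable tree satisfies, for measurable $F\geqslant0$,
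\begin{equation}\label{eq: normalization}
\None[F(\cT)]=\Gamma(1-1/\gamma)\,\N\left[\ind{\sigma>1}F(\mathsf{norm}(\cT))\right].
\end{equation}
\item \textbf{Re-rooting} \cite{DLG09,HPW}. Under $\None$, the tree re-rooted at a point sampled from $\mu$ again has law $\None$.
\end{enumerate}

For $\gamma<2$, let $\pi$ be the Lévy measure defined by $\psi(q)=\int_0^\infty(\e^{-qr}-1+qr)\,\pi(\dd r)$. Let $\P_r$ be the law of the tree formed by identifying the roots of the atoms of a Poisson measure with intensity $r\N$. Set
\[
\NB=2\N\quad\text{if }\gamma=2,\qquad\NB=\int_0^\infty r\,\pi(\dd r)\,\P_r\quad\text{if }\gamma<2.
\]
For $x\in\cT$, let $\mathcal{M}_x=\sum_i\delta_{(s_i,\cT_i)}$, where the $\cT_i$ are the nontrivial subtrees grafted on $\seg{\emptyset}{x}$ and $s_i$ is the height at which $\cT_i$ is grafted. Bismut's decomposition is the following statement. It is proved in \cite[Theorem 4.5]{DLG05} and \cite[Theorem 2.1]{AD}, and we use it in the form of \cite[Theorem 3.2]{Nas}.

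\begin{thm}\label{thm: Bismut}
Let $\mathcal{P}_t$ be a Poisson measure with intensity $\mathbf{1}_{(0,t)}(s)\,\dd s\otimes\NB$. For measurable $F\geqslant0$,
\[
\N\left[\int_\cT\mu(\dd x)\,F(H(x),\mathcal{M}_x)\right]=\int_0^\infty\E\left[F(t,\mathcal{P}_t)\right]\dd t.
\]
\end{thm}

For $\lambda>0$ and $t\in(0,\infty]$, a \emph{Poisson comb on $(0,t)$ with parameter $\lambda$} is a comb whose point measure is Poisson with intensity
\begin{equation}\label{eq: intensity}
\lambda\,\mathbf{1}_{(0,t)}(s)\,\dd s\,\frac{\dd u}{u^2}\qquad\text{on }(0,\infty)^2.
\end{equation}
Its dilation by $c$ is a Poisson comb on $(0,ct)$ with the same parameter. For two distinct points $x,y$ of a tree, let $\hat h_{x,y}$ be the dilation of $h_{x,y}$ by $1/d(x,y)$. This comb does not change when the metric of the tree is multiplied by a constant.

\begin{lemma}\label{lemma: absolute continuity}
Let $\cT$ have law $\None$ and, given $\cT$, let $U_1,U_2$ be independent with law $\mu$. The law of $\hat h_{U_1,U_2}$ is absolutely continuous with respect to that of a Poisson comb on $(0,1)$ with parameter
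\[
\lambda_\gamma=\frac{\gamma}{\gamma-1}.
\]
\end{lemma}
\begin{proof}
If $\gamma=2$, then $\NB[\hgt>u]=2v(u)=2/u$. If $\gamma<2$, then
\[
\NB[\hgt>u]=\int_0^\infty r\left(1-\e^{-rv(u)}\right)\pi(\dd r)=\psi'(v(u))=\frac{\gamma}{(\gamma-1)u}.
\]
In both cases, the heights of the atoms of $\mathcal{P}_t$ form a Poisson comb on $(0,t)$ with parameter $\lambda_\gamma$. Its dilation by $1/t$ is a Poisson comb on $(0,1)$. Let $B$ be a null set for the law of the latter. Theorem \ref{thm: Bismut} gives $\N[\int_\cT\mu(\dd x)\mathbf{1}_B(\hat h_{\emptyset,x})]=0$. By re-rooting at $U_1$ and then by \eqref{eq: normalization},
\begin{align*}
\P\bigl(\hat h_{U_1,U_2}\in B\bigr)&=\None\left[\int_\cT\mu(\dd x)\,\mathbf{1}_B(\hat h_{\emptyset,x})\right]\\
&=\Gamma(1-1/\gamma)\,\N\left[\frac{\ind{\sigma>1}}{\sigma}\int_\cT\mu(\dd x)\,\mathbf{1}_B(\hat h_{\emptyset,x})\right]=0.\qedhere
\end{align*}
\end{proof}

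We record a well-known consequence.

\begin{corollary}\label{cor: dense}
Almost surely under $\None$, the branching points are dense in every segment of $\cT$.
\end{corollary}
\begin{proof}
Given $\cT$, let $(U_i)_{i\geqslant1}$ be independent with law $\mu$. Almost surely this sequence is dense in $\cT$ and, by Lemma \ref{lemma: absolute continuity}, the branching points are dense in each $\seg{U_i}{U_j}$ with $i\neq j$. Let $x,p,q,y$ be distinct points lying in this order on a segment. Choose $U_i$ in the component of $\cT\setminus\{p\}$ containing $x$, and $U_j$ in the component of $\cT\setminus\{q\}$ containing $y$. Then $\seg{p}{q}\subset\seg{U_i}{U_j}$, so $\seg{p}{q}$ contains a branching point.
\end{proof}

\section{Zooming in on two independent Poisson combs}\label{section: zooming}

This section contains the main estimate of the paper.

\begin{thm}\label{thm: combs}
Let $h$ and $h'$ be independent Poisson combs on $(0,\infty)$ with parameters $\lambda$ and $\lambda'$, and let $\kappa=\lambda/(100\lambda')$. Almost surely, $h$ is $\kappa$-incompatible with $h'$.
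\end{thm}

\begin{proof}
Throughout the proof $m\geqslant2$ is an integer and $n=2^m$. A \emph{word} is a sequence $w=(w_1,\ldots,w_n)$ of $n$ permutations of $\{1,\ldots,m\}$.

\medskip\noindent
\textbf{Step 1: words displayed by $h$.} For $\epsilon>0$, consider the disjoint boxes
\[
Q_{i,j}(\epsilon)=\bigl((i-1)\epsilon,i\epsilon\bigr]\times\bigl(2^{j+1}\epsilon,2^{j+2}\epsilon\bigr],\qquad1\leqslant i\leqslant n,\quad1\leqslant j\leqslant m.
\]
We call the scale $\epsilon$ \emph{full} if each of these boxes contains exactly one atom $(s,h(s))$. In that case, let $s_{i,1}<\cdots<s_{i,m}$ be the positions of the atoms in $Q_{i,1}(\epsilon),\ldots,Q_{i,m}(\epsilon)$, arranged in increasing order. Let $w_i(k)$ be the index $j$ of the box containing the atom at $s_{i,k}$. This defines a word $w$, which we call the word \emph{displayed} by $h$ at scale $\epsilon$.

The intensity \eqref{eq: intensity} gives mass $\lambda2^{-j-2}$ to $Q_{i,j}(\epsilon)$. So the probability that $\epsilon$ is full does not depend on $\epsilon$ and equals
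\begin{equation}\label{eq: pm}
p_m=\prod_{j=1}^m\left(\lambda2^{-j-2}\e^{-\lambda2^{-j-2}}\right)^n\geqslant\left(\e^{-\lambda/4}\,(\lambda/4)^m\,2^{-m(m+1)/2}\right)^n.
\end{equation}
Set
\[
N_m=\lceil m/p_m\rceil\qquad\text{and}\qquad r_m=n^{-N_m-1}.
\]
The event that $\epsilon$ is full depends only on the atoms with height in $(4\epsilon,4n\epsilon]$. These intervals are disjoint for the $N_m$ scales $n^{-2},n^{-3},\ldots,r_m$, so the corresponding events are independent. Let $G_m$ be the event that at least one of these scales is full. Then
\begin{equation}\label{eq: Gm}
\P(G_m^c)=(1-p_m)^{N_m}\leqslant\e^{-m}.
\end{equation}
On $G_m$, let $\epsilon_m$ be the largest full scale in this list, and let $W_m$ be the word displayed at scale $\epsilon_m$. The event $G_m$ and the word $W_m$ are functions of $h$ alone.

\medskip\noindent
\textbf{Step 2: copies of a word in $h'$.} Consider a family of $mn$ positions
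\begin{equation}\label{eq: ordered}
0<y_{1,1}<\cdots<y_{1,m}<y_{2,1}<\cdots<y_{2,m}<\cdots<y_{n,1}<\cdots<y_{n,m}.
\end{equation}
Put $z_0=0$ and $z_i=y_{i,m}$. For $1\leqslant i\leqslant n$ and $1\leqslant j\leqslant m$, define
\begin{equation}\label{eq: L}
L_j(i)=z_{b2^j}-z_{(b-1)2^j},\qquad\text{where }b=\lceil i/2^j\rceil.
\end{equation}
This is the length occupied by the dyadic block of $2^j$ indices which contains $i$. We say that the family \eqref{eq: ordered} is a \emph{$K$-copy} of the word $w$ in $h'$ if
\begin{equation}\label{eq: copy}
h'(y_{i,k})\geqslant\frac{L_{w_i(k)}(i)}{2K}\qquad\text{for all }1\leqslant i\leqslant n,\ 1\leqslant k\leqslant m,
\end{equation}
and we call $z_n$ its \emph{size}. The next bound is proved in Section \ref{section: first moment}.

\begin{lemma}\label{lemma: first moment}
Fix a word $w$, $K>0$ and $\theta>0$. The probability that $h'$ contains a $K$-copy of $w$ with size in $[\e^{-\theta},1]$ is at most $\theta\,q_m(K)$, where
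\[
q_m(K)=\left(\frac{2\e\,(2K\lambda')^m}{(m-1)!}\,2^{-m(m+1)/2}\right)^n.
\]
\end{lemma}

Take $K=\kappa m$ and compare with \eqref{eq: pm}. The factors $2^{-m(m+1)/2}$ cancel. Since $1/(m-1)!\leqslant m(\e/m)^m$ and $8\e\kappa\lambda'/\lambda=8\e/100<1/4$, we get for large $m$
\[
\frac{q_m(\kappa m)}{p_m}\leqslant\left(\frac{2\e^{1+\lambda/4}\,(8\kappa m\lambda'/\lambda)^m}{(m-1)!}\right)^n\leqslant\left(2\e^{1+\lambda/4}\,m\,4^{-m}\right)^n\leqslant2^{-n}.
\]
Let $B_m$ be the event that $G_m$ holds and that $h'$ contains a $\kappa m$-copy of $W_m$ with size in $[\e^{-m^2N_m},1]$. As $h'$ is independent of $h$, we may condition on $h$ and apply Lemma \ref{lemma: first moment}. Using $N_mp_m\leqslant2m$, we obtain for large $m$
\begin{equation}\label{eq: Bm}
\P(B_m)\leqslant m^2N_m\,q_m(\kappa m)\leqslant2m^3\,2^{-n}.
\end{equation}
By \eqref{eq: Gm}, \eqref{eq: Bm} and the Borel-Cantelli lemma, almost surely $G_m\setminus B_m$ holds for all large $m$. We fix such a realization. The rest of the proof is deterministic.

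\medskip\noindent
\textbf{Step 3: an admissible time change produces a copy.} Let $\phi\colon[0,a]\to[0,\infty)$ be a time change. By restricting it, we may assume that $a\leqslant1$. We claim that
\begin{equation}\label{eq: claim}
D_\phi(r_m)\geqslant\kappa m\qquad\text{for all large }m.
\end{equation}
Take $m$ so large that $G_m\setminus B_m$ holds, that $4/n\leqslant a$ and $\phi(1/n)\leqslant1$, and that
\begin{equation}\label{eq: m large}
(\kappa m+1)^{-m(N_m+1)}\,\phi(a/2)\geqslant\e^{-m^2N_m}.
\end{equation}
The last condition holds for large $m$ because $\log(\kappa m+1)=o(m)$. Suppose, for a contradiction, that $\phi$ is $(K,r_m)$-admissible with $K=\kappa m$.

Write $\epsilon=\epsilon_m$ and $w=W_m$, and let $s_{i,k}$ be the positions from Step 1. Since $r_m\leqslant\epsilon\leqslant n^{-2}$, we have
\[
s_{i,k}\in(0,1/n]\subset(0,a]\qquad\text{and}\qquad h(s_{i,k})\in(4\epsilon,4n\epsilon]\subset[r_m,a].
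\]
The positions $y_{i,k}=\phi(s_{i,k})$ satisfy \eqref{eq: ordered}. To check \eqref{eq: copy}, fix $i$ and $k$, and let $s=s_{i,k}$, $j=w_i(k)$ and $b=\lceil i/2^j\rceil$. With the convention $s_{0,m}=0$, put
\[
t_-=s_{(b-1)2^j,m}\qquad\text{and}\qquad t_+=s_{b2^j,m}.
\]
Then $t_-\leqslant s\leqslant t_+$ and $t_+-t_-\leqslant(2^j+1)\epsilon\leqslant2^{j+1}\epsilon<h(s)$. Condition (B), applied with $t=t_-$ and with $t=t_+$, gives
\[
L_j(i)=\phi(t_+)-\phi(t_-)\leqslant2K\,h'(\phi(s)).
\]
So $(y_{i,k})$ is a $K$-copy of $W_m$ in $h'$.

Its size is $\phi(s_{n,m})$, and $r_m\leqslant(n-1)\epsilon<s_{n,m}\leqslant1/n$. Hence the size lies in $[\phi(r_m),1]$. Let $l$ be the largest integer with $2^lr_m\leqslant a$. Then $2^lr_m>a/2$ and $0\leqslant l\leqslant\log_2(1/r_m)=m(N_m+1)$. Applying (A) at the points $r_m,2r_m,\ldots,2^{l-1}r_m$, we get
\[
\phi(a/2)\leqslant\phi(2^lr_m)\leqslant(K+1)^{m(N_m+1)}\phi(r_m).
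\]
By \eqref{eq: m large}, the size of the copy lies in $[\e^{-m^2N_m},1]$. Thus $B_m$ holds, which is a contradiction. This proves \eqref{eq: claim}.

\medskip\noindent
\textbf{Step 4: the rate.} By \eqref{eq: pm}, we have $\log(1/p_m)=O(m^22^m)$. Since $\log(1/r_m)=m(N_m+1)\log2\leqslant3m^2/p_m$, it follows that $\log\log(1/r_m)\leqslant\e^m$ for large $m$. For small $r$, take $m=\lfloor\Lambda(r)\rfloor$. Then $\log\log(1/r)\geqslant\e^m$, so $r\leqslant r_m$. By \eqref{eq: claim},
\[
D_\phi(r)\geqslant D_\phi(r_m)\geqslant\kappa\lfloor\Lambda(r)\rfloor.
\]
This is \eqref{eq: incompatible}.
\end{proof}

We now zoom in at the teeth of a comb instead of its origin. Extend each comb by $0$ on $(-\infty,0]$. For $s>0$ and a direction $\omega\in\{-1,1\}$, let
\[
h^{s,\omega}(t)=h(s+\omega t),\qquad t>0,
\]
be the comb seen from $s$ in direction $\omega$.

\begin{corollary}\label{cor: Palm}
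Let $h$ and $h'$ be Poisson combs on $(0,1)$ with parameters $\lambda$ and $\lambda'$, and let $\kappa=\lambda/(100\lambda')$. Assume that either $h$ and $h'$ are independent, or $h'=h$. Almost surely, $h^{s,\omega}$ is $\kappa$-incompatible with $(h')^{s',\omega'}$ for all directions $\omega,\omega'$, every tooth $s$ of $h$ and every tooth $s'$ of $h'$, provided that $s'\neq s$ in the case $h'=h$.
\end{corollary}
\begin{proof}
Fix $\omega$ and $\omega'$, and call $(s,s')$ bad if the incompatibility fails. We compute the mean number of bad pairs of teeth with the multivariate Mecke formula \cite[Theorem 4.4]{LP}. It is the integral over $(s,u)$ and $(s',u')$, against the product of the two intensities, of the probability that $(s,s')$ is bad after the atom $(s,u)$ has been added to $h$ and the atom $(s',u')$ to $h'$. When $h'=h$, both atoms are added to $h$.

Fix distinct $s,s'\in(0,1)$. Adding finitely many atoms does not change the germs of $h^{s,\omega}$ and $(h')^{s',\omega'}$. Choose $\delta>0$ such that the $\delta$-neighborhoods of $s$ and $s'$ are disjoint and contained in $(0,1)$. In both cases, the restrictions of $h^{s,\omega}$ and $(h')^{s',\omega'}$ to $(0,\delta)$ are independent Poisson combs on $(0,\delta)$ with parameters $\lambda$ and $\lambda'$. By Lemma \ref{lemma: germ} and Theorem \ref{thm: combs}, the pair $(s,s')$ is bad with probability zero. The integral therefore vanishes.
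\end{proof}

\section{Dilatation of embeddings of stable trees}\label{section: embeddings}

In this section $\cT$ and $\cT'$ are normalized stable trees with indices $\gamma$ and $\gamma'$. We treat two cases together:
\begin{enumerate}[label=(\Roman*),leftmargin=*]
\item $\cT$ and $\cT'$ are independent;
\item $\cT'=\cT$, so that $\gamma'=\gamma$.
\end{enumerate}
In both cases we set
\[
\kappa=\frac{\lambda_\gamma}{100\lambda_{\gamma'}}=\frac{\gamma(\gamma'-1)}{100\,\gamma'(\gamma-1)}.
\]

\begin{proposition}\label{prop: branching points}
Almost surely, the following holds. Let $b$ and $b'$ be branching points of $\cT$ and $\cT'$ respectively, with $b'\neq b$ in case \textup{(II)}. Then for all $y\in\cT\setminus\{b\}$ and $y'\in\cT'\setminus\{b'\}$, the comb $h_{b,y}$ is $\kappa$-incompatible with $h_{b',y'}$.
\end{proposition}
\begin{proof}
Given $\cT$, let $(U_i)_{i\geqslant1}$ be independent with law $\mu$. Almost surely this sequence is dense, so it visits every component of the complement of every point.

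In case (I), sample $(U'_i)_{i\geqslant1}$ in $\cT'$ in the same way, independently. For $i\neq j$ and $k\neq l$, Lemma \ref{lemma: absolute continuity} shows that the law of $(\hat h_{U_i,U_j},\hat h_{U'_k,U'_l})$ is absolutely continuous with respect to the law of two independent Poisson combs. By Lemma \ref{lemma: germ} the dilations play no role. So almost surely the conclusion of Corollary \ref{cor: Palm} holds for all the countably many pairs $(h_{U_i,U_j},h_{U'_k,U'_l})$.

Given $b$ and $y$, choose $U_j$ in the component of $\cT\setminus\{b\}$ containing $y$, and $U_i$ in another component. Then $s=d(U_i,b)$ is a tooth of $h=h_{U_i,U_j}$. Since $\seg{b}{y}$ and $\seg{b}{U_j}$ share an initial segment, $h_{b,y}$ has the same germ as $h^{s,1}$. We do the same in $\cT'$ and conclude by Lemma \ref{lemma: germ}.

In case (II), the same argument shows that almost surely the conclusion of Corollary \ref{cor: Palm} holds with $h=h'=h_{U_i,U_j}$, for all $i\neq j$. It remains to find the two germs on a single segment $\seg{U_i}{U_j}$.

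Let $C$ be the component of $\cT\setminus\{b\}$ containing $y$. If $b'\notin C$, let $V=C$. Otherwise, let $V$ be any other component of $\cT\setminus\{b\}$. In the same way, using $y'$, define components $C'$ and $V'$ of $\cT\setminus\{b'\}$, with $b\notin V'$. Choose $U_i\in V$ and $U_j\in V'$. Then $\seg{U_i}{U_j}$ is the concatenation of $\seg{U_i}{b}$, $\seg{b}{b'}$ and $\seg{b'}{U_j}$. Thus $s=d(U_i,b)$ and $s'=d(U_i,b')$ are distinct teeth of $h=h_{U_i,U_j}$.

On one side of $b$ this segment enters $V$, and on the other side it enters the component containing $b'$. One of these two components is $C$. Hence $h_{b,y}$ has the same germ as $h^{s,\omega}$ for some $\omega$. Likewise $h_{b',y'}$ has the same germ as $h^{s',\omega'}$ for some $\omega'$. We conclude again by Lemma \ref{lemma: germ}.
\end{proof}

For an embedding $f\colon O\to\cT'$ of an open set $O\subset\cT$, define the open set
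\[
O_f=O\quad\text{in case (I)},\qquad O_f=\{x\in O\colon\,f(x)\neq x\}\quad\text{in case (II)}.
\]

\begin{thm}\label{thm: general}
In both cases, almost surely, the following holds for every open set $O\subset\cT$ and every embedding $f\colon O\to\cT'$.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item For every segment $S\subset O_f$ and every $a>0$,
\[
\liminf_{r\to0}\frac{1}{\Lambda(r)}\,\sup_{x\in S}\ \sup_{r\leqslant\rho\leqslant a}K_f(x,\rho)\geqslant\kappa.
\]
\item The set $\{x\in O_f\colon\,K_f(x)<\infty\}$ is meager in $O_f$. Its intersection with any segment $S\subset O_f$ is meager in $S$.
\end{enumerate}
\end{thm}
\begin{proof}
We work on the event of probability one given by Corollary \ref{cor: dense} and Proposition \ref{prop: branching points}. This event does not depend on $O$ or $f$.

To prove (i), choose a branching point $b\in S$ and a point $y\in S\setminus\{b\}$. By Lemma \ref{lemma: transfer}-(i), $f(b)$ is a branching point of $\cT'$. In case (II) it differs from $b$, because $b\in O_f$. So $h_{b,y}$ is $\kappa$-incompatible with $h_{f(b),f(y)}$. Decreasing $a$ only strengthens the claim, so we may assume that Lemma \ref{lemma: transfer}-(ii) applies to the segment $\seg{b}{y}\subset S$. Then (i) follows from \eqref{eq: transfer} and \eqref{eq: incompatible}.

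To prove (ii), let $k\geqslant1$ and let $E_k$ be the set of $x\in O_f$ such that, for all $y,z\in O$,
\[
d(x,y)<d(x,z)<1/k\quad\Longrightarrow\quad d'(f(x),f(y))\leqslant k\,d'(f(x),f(z)).
\]
For fixed $y$ and $z$, the failure of this implication is an open condition on $x$. Hence $E_k$ is closed in $O_f$. By \eqref{eq: dilatation}, every $x\in O_f$ with $K_f(x)<\infty$ belongs to some $E_k$.

Suppose that $E_k$ contains a segment $S$. Take $a\in(0,1/k)$ such that the closed $a$-neighborhood of $S$ lies in $O$. Let $x\in S$ and $0<\rho\leqslant a$. Any point $y$ with $d(x,y)=\rho$ is a limit of points of $\seg{x}{y}\subset O$ at distance less than $\rho$ from $x$. By continuity of $f$, we get $K_f(x,\rho)\leqslant k$. This contradicts (i).

So $E_k$ contains no segment. It is therefore nowhere dense in $O_f$, and its intersection with any segment of $O_f$ is nowhere dense in that segment. Taking the union over $k$ gives (ii).
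\end{proof}

\begin{proof}[Proof of Theorems \ref{thm: independent}, \ref{thm: rigid} and \ref{thm: rate}]
The set $O_f$ is open in a compact metric space, so it is a Baire space. By Theorem \ref{thm: general}-(ii), the points where $K_f=\infty$ are dense in $O_f$. In case (I) this is Theorem \ref{thm: independent}. In case (II), if $K_f$ is finite everywhere, then $O_f$ must be empty, which is Theorem \ref{thm: rigid}. Finally, Theorem \ref{thm: rate} follows from Theorem \ref{thm: general}-(i) in case (I), with $O=\cT$.
\end{proof}

In particular, stable trees have no deterministic quasisymmetric model.

\begin{corollary}\label{cor: no model}
For every metric space $X$ and every $\gamma\in(1,2]$, the normalized stable tree with index $\gamma$ is almost surely not quasisymmetrically equivalent to $X$.
\end{corollary}
\begin{proof}
Let $A$ be the set of trees which are quasisymmetrically equivalent to $X$. By Theorem \ref{thm: independent}, $A\times A$ is contained in a Borel set $B$ which is null for $\None\otimes\None$. By Fubini's theorem, the section $B_T=\{T'\colon\,(T,T')\in B\}$ is null for all $T$ outside a null set $A_0$. If $A\subset A_0$, we are done. Otherwise pick $T\in A\setminus A_0$. Then $A\subset B_T$, so $A$ is again null.
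\end{proof}

\section{A zero-one law for the Brownian tree}\label{section: zero-one}

Here $\gamma=2$. A \emph{marked Brownian tree} is a normalized Brownian tree $\cT$ together with two independent points $x_1,x_2$ of law $\mu$. Sample a third point $x_3$, and let $b$ be the branching point which separates $x_1$, $x_2$ and $x_3$. For $i\in\{1,2,3\}$, let $\cT_i$ be the closure of the component of $\cT\setminus\{b\}$ containing $x_i$, marked at $b$ and $x_i$. Aldous \cite{Ald94} proved the following, see also \cite[Section 2]{BS}. The vector of the masses $\mu(\cT_i)$ has the Dirichlet law with parameters $(1/2,1/2,1/2)$. After normalization, the three pieces are independent marked Brownian trees, independent of this vector.

Iterating this decomposition gives marked pieces $\cT_u$, indexed by the finite sequences $u$ of elements of $\{1,2,3\}$. The two marks of $\cT_u$ belong to $\cT_{u1}$ and $\cT_{u2}$. The $3^k$ pieces of generation $|u|=k$ cover $\cT$. They are glued to each other only at their marks, according to a deterministic pattern. Set
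\[
\sigma_u=\mu(\cT_u),\qquad\cF_k=\sigma(\sigma_u\colon\,|u|\leqslant k),\qquad\cF_\infty=\bigvee_{k\geqslant0}\cF_k.
\]
By induction, the normalized pieces $(\mathsf{norm}(\cT_u),\,|u|=k)$ are independent marked Brownian trees, independent of $\cF_k$.

The next lemma is essentially due to Croydon and Hambly \cite{CH}. A short proof is given in Section \ref{section: reconstruction}.

\begin{lemma}\label{lemma: reconstruction}
As an element of $\mathbb{K}$, the tree $\cT$ is almost surely equal to an $\cF_\infty$-measurable random variable.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm: zero-one}]
Let $\cT^{(k)}$ be the tree obtained by gluing the normalized pieces of generation $k$ according to the same pattern as in $\cT$. It is independent of $\cF_k$. The natural bijection from $\cT$ to $\cT^{(k)}$ multiplies lengths in the piece $\cT_u$ by $\sigma_u^{-1/2}$. There are finitely many pieces, so this bijection is bi-Lipschitz. Therefore
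\[
\{\cT\in A\}=\{\cT^{(k)}\in A\},
\]
and this event is independent of $\cF_k$. As $k$ is arbitrary, it is independent of $\cF_\infty$. By Lemma \ref{lemma: reconstruction} it is independent of itself, so its probability is $0$ or $1$.

Now let $I$ be a Borel map as in the second assertion. Bi-Lipschitz homeomorphisms are quasisymmetric, so the first assertion applies to the preimage under $I$ of any Borel set. The law of $I(\cT)$ is thus a $\{0,1\}$-valued probability measure on a standard Borel space, that is, a Dirac mass.
\end{proof}

\section{Technical lemmas}\label{section: technical}

\subsection{Proof of Lemma \ref{lemma: first moment}}\label{section: first moment}
Let $Z$ be the number of $K$-copies of $w$ in $h'$ with size in $[\e^{-\theta},1]$. It is enough to show that $\E[Z]\leqslant\theta q_m(K)$.

By \eqref{eq: copy}, the $mn$ positions of a copy are distinct teeth of $h'$. The teeth of height at least $u$ have intensity $\lambda'/u$ per unit length. The Mecke formula gives
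\begin{align*}
\E[Z]&=\int\ind{\e^{-\theta}\leqslant z_n\leqslant1}\prod_{i=1}^n\prod_{k=1}^m\frac{2K\lambda'}{L_{w_i(k)}(i)}\,\dd y\\
&=(2K\lambda')^{mn}\int\ind{\e^{-\theta}\leqslant z_n\leqslant1}\prod_{i=1}^n\prod_{j=1}^m\frac{1}{L_j(i)}\,\dd y,
\end{align*}
where $\dd y$ is the Lebesgue measure on the families satisfying \eqref{eq: ordered}. The second equality holds because each $w_i$ is a permutation.

The integrand depends only on the lengths $\ell_i=z_i-z_{i-1}$, $1\leqslant i\leqslant n$. For each $i$, integrating over the ordered points $y_{i,1}<\cdots<y_{i,m-1}$ of the interval $(z_{i-1},z_i)$ produces a factor $\ell_i^{m-1}/(m-1)!$. Moreover, $L_m(i)=z_n$ for every $i$, since $n=2^m$. Hence
\begin{equation}\label{eq: mean}
\E[Z]=\left(\frac{(2K\lambda')^m}{(m-1)!}\right)^n\int_{(0,\infty)^n}\frac{\ind{\e^{-\theta}\leqslant z_n\leqslant1}}{z_n^{\,n}}\prod_{j=1}^{m-1}\left(\prod_{i=1}^n\frac{\ell_i}{L_j(i)}\right)\dd\ell_1\cdots\dd\ell_n,
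\end{equation}
where $z_n=\ell_1+\cdots+\ell_n$.

Fix $j\leqslant m-1$. By \eqref{eq: L}, the ratios $\ell_i/L_j(i)$ add up to $1$ over each dyadic block of $2^j$ indices. By the inequality of arithmetic and geometric means, their product over one block is at most $(2^{-j})^{2^j}$. There are $n/2^j$ blocks, so
\begin{equation}\label{eq: AMGM}
\prod_{i=1}^n\frac{\ell_i}{L_j(i)}\leqslant2^{-jn}.
\end{equation}
The image of the Lebesgue measure on $(0,\infty)^n$ under $(\ell_i)\mapsto z_n$ has density $z^{n-1}/(n-1)!$. Using $n!\geqslant(n/\e)^n$, $n\leqslant2^n$ and $n=2^m$, we get
\begin{equation}\label{eq: top level}
\int_{(0,\infty)^n}\frac{\ind{\e^{-\theta}\leqslant z_n\leqslant1}}{z_n^{\,n}}\,\dd\ell_1\cdots\dd\ell_n=\frac{\theta}{(n-1)!}\leqslant\theta\,n\left(\frac{\e}{n}\right)^n\leqslant\theta\,(2\e)^n\,2^{-mn}.
\end{equation}
Inserting \eqref{eq: AMGM} and \eqref{eq: top level} into \eqref{eq: mean} yields
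\[
\E[Z]\leqslant\theta\left(\frac{2\e\,(2K\lambda')^m}{(m-1)!}\right)^n\prod_{j=1}^m2^{-jn}=\theta\,q_m(K),
\]
as required.\qed

\subsection{Proof of Lemma \ref{lemma: reconstruction}}\label{section: reconstruction}
Let $R_u$ be the distance in $\cT$ between the two marks of $\cT_u$, and let $R=d(x_1,x_2)$. The diameter of $\cT$ is at most a constant times the maximum of a normalized Brownian excursion, so $\diam(\cT)$ and $R$ have moments of all orders.

The segment between the marks of $\cT_u$ is cut into two parts, one in $\cT_{u1}$ and one in $\cT_{u2}$. So for every $l\geqslant1$,
\[
R_u=\sum_{u'\in\{1,2\}^l}R_{uu'}.
\]
Given $\cF_{|u|+l}$, the terms of this sum are independent, and $\sigma_{uu'}^{-1/2}R_{uu'}$ has the law of $R$. Each coordinate of the Dirichlet vector has mean $1/3$, so
\[
\E\left[\left(R_u-\E[R_u\mid\cF_{|u|+l}]\right)^2\right]=\operatorname{Var}(R)\sum_{u'\in\{1,2\}^l}\E[\sigma_{uu'}]\leqslant\operatorname{Var}(R)\,(2/3)^l.
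\]
Letting $l\to\infty$ shows that $R_u$ is $\cF_\infty$-measurable, up to a null set.

Let $V_k\subset\cT$ be the finite set of marks of the pieces of generation $k$. The distance between two of these marks is the sum of the $R_u$ over a deterministic set of indices $u$ with $|u|=k$. So the metric space $V_k$ is $\cF_\infty$-measurable, up to a null set. Each coordinate of the Dirichlet vector has second moment $1/5$, so
\[
\E\left[\max_{|u|=k}\diam(\cT_u)^4\right]\leqslant\E\left[\diam(\cT)^4\right]\sum_{|u|=k}\E[\sigma_u^2]=\E\left[\diam(\cT)^4\right](3/5)^k.
\]
This bound is summable in $k$. Since every piece of generation $k$ meets $V_k$, the Hausdorff distance between $V_k$ and $\cT$ tends to $0$ almost surely. Thus $V_k\to\cT$ in $\mathbb{K}$ almost surely, and the lemma follows.\qed

\end{document}
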